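\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,a4wide,hyperref}

\DeclareMathOperator{\BO}{BO}
\DeclareMathOperator{\OB}{OB}
\DeclareMathOperator{\id}{id}
\newcommand{\p}{\partial}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\renewcommand{\SS}{{\mathbb S}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cA}{{\mathcal A}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{thmA}{Theorem~\ref{thm:five}}
\newtheorem*{thmBa}{Theorem~\ref{thm:weak}.(a)}
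\newtheorem*{thmBb}{Theorem~\ref{thm:weak}.(b)}
\newtheorem*{thmBc}{Theorem~\ref{thm:weak}.(c)}
\newtheorem*{thmCa}{Theorem~\ref{thm:exact}.(a)}
\newtheorem*{thmCb}{Theorem~\ref{thm:exact}.(b)}
\numberwithin{equation}{section}

\title{On the fillability of Bourgeois contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A contact open book on a manifold $V$ determines a Bourgeois contact structure on $V\times\TT^2$. We prove that in dimension $5$ this structure is strongly fillable if and only if the monodromy is trivial, and that in every odd dimension from $5$ on there are Bourgeois structures without any weak filling. For simply connected pages of dimension at least $6$, we show that an exact filling forces the monodromy to be smoothly trivial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bourgeois \cite{Bo} showed how to turn an open book supporting a contact manifold $(V,\xi)$ into a contact structure on $V\times\TT^2$. If the open book has page $\Sigma$, of dimension $2n\ge2$, and monodromy $\phi$, we call the resulting contact manifold $\BO(\Sigma,\phi)$. We write $V_\pm=\OB(\Sigma,\phi^{\pm1})$ for the contact manifolds with page $\Sigma$ and monodromy $\phi^{\pm1}$.

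Lisi, Marinkovi\'c and Niederkr\"uger \cite[Theorems~A and~B]{LMN}, building on \cite{MNW}, gave two sufficient conditions for fillability:
\begin{quote}
$V_+$ or $V_-$ weakly fillable $\Rightarrow$ $\BO(\Sigma,\phi)$ weakly fillable,\\
$\Sigma$ Weinstein and $\phi=\id$ $\Rightarrow$ $\BO(\Sigma,\phi)$ Weinstein fillable.
\end{quote}
They also obstructed subcritical fillings, and they asked whether a Bourgeois structure can be overtwisted, and whether it can fail to be weakly fillable \cite[Question~1.2]{LMN}. Bourgeois structures are now known to be tight, by Bowden, Gironella and Moreno \cite{BGM} in dimension $5$ and by Avdek and Zhou \cite{AZ} in general. This article is about the converses of the two implications.

It is shown in \cite{BGM} that the rational homology of the page injects into that of any strong filling. In dimension $5$ this decides strong fillability when $V$ is a rational homology sphere or $\Sigma$ is a pair of pants, but it only sees the homological behavior of $\phi$. The same authors suggested that strong fillability might always force $\phi$ to be trivial, at least smoothly. We confirm this in dimension $5$.

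\begin{maintheorem}\label{thm:five}
If $\Sigma$ is a surface, the following are equivalent:
\begin{itemize}
\item[(i)] $\BO(\Sigma,\phi)$ is strongly fillable;
\item[(ii)] $\BO(\Sigma,\phi)$ is Weinstein fillable;
\item[(iii)] $\phi$ is isotopic to the identity relative to $\p\Sigma$.
\end{itemize}
\end{maintheorem}

The proof goes through weak fillings. We sort these according to the sign of the area of the torus,
\[
c=c(W,\omega)=\frac1{4\pi^2}\int_{\{*\}\times\TT^2}\omega\;.
\]
The next theorem holds in every dimension, and makes no semipositivity assumption.

\begin{maintheorem}\label{thm:weak}
Let $(W,\omega)$ be a weak filling of $\BO(\Sigma,\phi)$.
\begin{itemize}
\item[(a)] If $c>0$, then $V_+$ is tight. If $c<0$, then $V_-$ is tight.
\item[(b)] If the filling is strong, then both $V_+$ and $V_-$ are tight.
\item[(c)] If $c=0$, then $\phi(\Delta_-)\cdot\Delta_+=\Delta_-\cdot\Delta_+$ for all properly embedded oriented disks $\Delta_\pm\subset\Sigma$ with complementary dimensions and disjoint boundaries.
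\end{itemize}
\end{maintheorem}

The closest earlier result is due to Cardona and Gironella \cite[Corollary~1.6]{CG}. Using holomorphic disks, they proved (a) for semipositive fillings whose class $[\omega|_{\p W}]$ is pulled back from $\TT^2$, and they pointed out that the sign matters. We need arbitrary classes for two reasons. We deduce (b) from (a) by perturbing a strong filling in two opposite directions, and we want to rule out \emph{all} weak fillings of a given manifold. Doing so answers \cite[Question~1.2.(b)]{LMN}.

\begin{corollary}\label{cor:nonfillable}
Let $(V,\xi)$ be a closed overtwisted contact manifold of any dimension. The Bourgeois structure of every positively stabilized open book supporting $\xi$ has no weak filling.
\end{corollary}

Such open books always exist \cite{Gi}. Tight contact structures without weak fillings are known to be abundant in high dimensions \cite{MNW,BGMZ,Zh}; the point here is that the Bourgeois construction itself produces them. For some pages Theorem~\ref{thm:weak} decides weak fillability completely.

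\begin{corollary}\label{cor:pants}
Let $\Sigma$ be a pair of pants with boundary Dehn twists $\tau_1,\tau_2,\tau_3$. Then $\BO(\Sigma,\tau_1^{k_1}\tau_2^{k_2}\tau_3^{k_3})$ is weakly fillable if and only if all $k_j\ge0$ or all $k_j\le0$.
\end{corollary}

We also obtain an analogue of Theorem~\ref{thm:five} for a family of pages in every higher dimension. The Milnor fiber $A_m^{2n}$ is the linear plumbing of $m$ copies of $T^*\SS^n$. The Dehn twists along its $m$ zero sections assign a monodromy $\phi_\gamma$ to each braid $\gamma\in B_{m+1}$.

\begin{corollary}\label{cor:braids}
For $n\ge2$, the manifold $\BO(A_m^{2n},\phi_\gamma)$ is strongly fillable if and only if $\gamma=1$. In particular, $\BO(T^*\SS^n,\tau^k)$ is strongly fillable only for $k=0$.
\end{corollary}

The last statement was left open in \cite{BGM} when $n$ and $k$ are even. For $n=2$ every monodromy of $A_m^4$ comes from a braid \cite{Wu}, so Theorem~\ref{thm:five} holds for these pages, with symplectic isotopy in (iii).

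For exact fillings we can treat much more general pages. Part~(a) below is the smooth triviality suggested in \cite{BGM}.

\begin{maintheorem}\label{thm:exact}
Suppose that $\BO(\Sigma,\phi)$ has an exact filling.
\begin{itemize}
\item[(a)] If $\Sigma$ is simply connected and $\dim\Sigma\ge6$, then $\phi$ is smoothly isotopic to the identity relative to $\p\Sigma$.
\item[(b)] For any page, every closed exact Lagrangian $L\subset\Sigma$ is isomorphic to $\phi(L)$ in the ungraded cohomological Fukaya category over $\ZZ_2$.
\end{itemize}
\end{maintheorem}

These results stop short of the full converses, which we have not been able to decide.

\begin{question}
\begin{itemize}
\item[(a)] If $\dim\Sigma\ge4$ and $\BO(\Sigma,\phi)$ is strongly fillable, is $\phi$ symplectically isotopic to the identity?
\item[(b)] If $\BO(\Sigma,\phi)$ is weakly fillable, is one of $V_\pm$ weakly fillable?
\end{itemize}
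\end{question}

In (b) we do not even obtain tightness of one of $V_\pm$ when $c=0$ and the torus is null-homologous in the filling.

Section~\ref{sec:prelim} collects the results we use. Fillings with $c\neq0$ are studied in Section~\ref{sec:nonzero}, strong fillings in Section~\ref{sec:strong}, fillings with $c=0$ in Section~\ref{sec:zero}, and exact fillings in Section~\ref{sec:exact}. The appendix states what we need about counting holomorphic spheres.

\section{The Bourgeois structure and its fillings}\label{sec:prelim}

Pages are connected Liouville domains, monodromies are supported in the interior of the page, and fillings are connected.

Let $V=V_+$. Following \cite{LMN}, a \textbf{representation} of the open book is a contact form $\alpha_V$ together with a function $f=f_1+if_2\colon V\to\CC$ defining the open book, such that $d(\alpha_V/|f|)$ is an ideal Liouville structure on each page. With coordinates $y_1,y_2\in\RR/2\pi\ZZ$ on $\TT^2$, the Bourgeois structure is the kernel of
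\[
\alpha_V+\beta\;,\qquad \beta=f_1\,dy_1-f_2\,dy_2\;.
\]
Its isotopy class does not depend on the representation \cite[Section~2]{LMN}. In particular, $\beta$ may be multiplied by any positive constant. We orient $\TT^2$ by $dy_1\wedge dy_2$.

Take $\alpha_V$ adapted to the open book, and let $|f|$ be a non-decreasing function of the radius near the binding and constant elsewhere. As in the proof of \cite[Lemma~3.1]{LMN}, this gives a representation with
\begin{equation}\label{eq:mu}
\mu_1:=n\,\alpha_V\wedge d\alpha_V^{n-1}\wedge df_1\wedge df_2\ge0\;,\qquad
\mu_2:=(f_1\,df_2-f_2\,df_1)\wedge d\alpha_V^n\ge0\;.
\end{equation}

\begin{theorem}[{\cite[Theorems~A and~B, Lemma~3.3]{LMN}}]\label{thm:LMN}
If $V_+$ is weakly fillable, so is $\BO(\Sigma,\phi)$. If $\Sigma$ is Weinstein, then $\BO(\Sigma,\id)$ is Weinstein fillable. There is a contactomorphism $\BO(\Sigma,\phi)\to\BO(\Sigma,\phi^{-1})$ that sends the class $[\{*\}\times\TT^2]$ to its negative.
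\end{theorem}

\begin{theorem}[{\cite[Theorems~C and~D]{BGM}}]\label{thm:BGM}
Let $W$ be a strong filling of $\BO(\Sigma,\phi)$. Then $H_*(\TT^2;\QQ)\to H_*(W;\QQ)$ is injective. If $W$ is exact, the inclusion $\Sigma\times\TT^2\to W$ is surjective on $\pi_1$ and an isomorphism on integral homology.
\end{theorem}

Suppose that $\Sigma$ is obtained from $\Sigma_0$ by attaching a Weinstein handle along the boundary of a Lagrangian disk. Let $L$ be the union of this disk with the core, and let $\phi_0$ be supported in $\Sigma_0$. Then $(\Sigma,\phi_0\tau_L^{\pm1})$ is a positive, respectively negative, \textbf{stabilization}. Negative stabilizations are overtwisted \cite{CMP}. Since conjugating the monodromy does not change the contact manifold, $V_-$ is overtwisted whenever $(\Sigma,\phi)$ is a positive stabilization.

A compact symplectic manifold $(W^{2m},\omega)$ is a \textbf{weak filling} of its boundary $(M,\ker\alpha)$ if
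\[
\alpha\wedge\bigl(s\,d\alpha+(1-s)\,\omega|_M\bigr)^{m-1}>0\qquad\text{for all }s\in[0,1]\;.
\]
This is an open condition on $\omega$. We recall the following lemma from \cite{MNW}.

\begin{lemma}\label{lem:collar}
Let $(W,\omega)$ be a weak filling of $(M,\ker\alpha)$, and let $\Omega$ be a closed $2$-form on $M$ cohomologous to $\omega|_M$. Then $\omega$ extends to a symplectic form on $W\cup([0,\infty)\times M)$ that equals $d(t\alpha)+\Omega$ for large $t$.
\end{lemma}

\begin{proof}
In a suitable collar $\omega=d(t\alpha)+\omega|_M$, and this formula is symplectic for all $t\ge0$. Write $\Omega-\omega|_M=d\nu$ and add $d(\chi(t/T)\,\nu)$, where $\chi$ goes from $0$ to $1$ on $[1,2]$. After rescaling $t$ and dividing by $T$, the result on this interval is $d(t\alpha)+O(1/T)$, which is symplectic for large $T$.
\end{proof}

\section{Fillings in which the torus has non-zero area}\label{sec:nonzero}

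We will prove the following more general form of Theorem~\ref{thm:weak}.(a). Cobordisms go from their concave to their convex boundary.

\begin{proposition}\label{prop:main}
Let $(W,\omega)$ be a weak filling of $\BO(\Sigma,\phi)$ with $c>0$, and let $X$ be a connected strong symplectic cobordism from $V_+$ to a connected overtwisted contact manifold $V'$. Then $[\omega|_{\p W}]$ does not extend to a class in $H^2(X\times\TT^2;\RR)$.
\end{proposition}

By the K\"unneth formula, $[\omega|_{\p W}]$ is represented by
\begin{equation}\label{eq:Omega}
\Omega=a+b_1\wedge dy_1-b_2\wedge dy_2+c\,dy_1\wedge dy_2
\end{equation}
with closed forms $a,b_1,b_2$ on $V$. The first step removes the open book from the picture.

\begin{lemma}\label{lem:straighten}
If $c>0$, then $\omega$ extends to a symplectic form on $W\cup([0,\infty)\times V\times\TT^2)$ that equals $d(t\alpha_V)+\Omega$ for large $t$.
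\end{lemma}

\begin{proof}
Use a representation satisfying \eqref{eq:mu}. Let $0<\epsilon<1$, and let $g(t)$ be any function with
\begin{equation}\label{eq:g}
0\le g\le\epsilon t\;,\qquad |g'|\le\epsilon\;,\qquad gg'\ge-\epsilon\;.
\end{equation}
We claim that, for $\epsilon$ small enough independently of $g$, the form $\omega_g=d(t\alpha_V+g\beta)+\Omega$ is symplectic on $\{t\ge1/\epsilon\}$. Setting $\kappa=d(t\alpha_V)+a$ and $P_j=d(gf_j)+b_j$, we have
\[
\omega_g^{n+2}=(n+2)\,\bigl[\,c\,\kappa^{n+1}+(n+1)\,\kappa^n\wedge P_1\wedge P_2\,\bigr]\wedge dy_1\wedge dy_2\;.
\]
Measure forms with the sum of $(dt/t)^2$ and a fixed metric on $V$. Then $d(t\alpha_V)=O(t)$ and $d(gf_j)=O(\epsilon t)$, while $a$ and $b_j$ are $O(1)$. For $t\ge1/\epsilon$, each term in the bracket that contains $a$, $b_1$ or $b_2$ is therefore $O(\epsilon t^{n+1})$. Computing the other terms, and writing $\mu=\alpha_V\wedge d\alpha_V^n$, we find that the bracket equals
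\[
(n+1)\,t^n\,dt\wedge\Bigl(\bigl(c+O(\epsilon)\bigr)\,\mu+\frac{g^2}{t}\,\mu_1+gg'\,\mu_2\Bigr)\;.
\]
By \eqref{eq:mu} and \eqref{eq:g}, this is positive for small $\epsilon$.

Fix such an $\epsilon$. By Gray stability we may regard $W$ as a weak filling of $\ker(\alpha_V+\epsilon\beta)$, without changing $[\omega|_{\p W}]$. Lemma~\ref{lem:collar} provides an end on which the symplectic form is $\omega_g$ with $g=\epsilon t$. Far out on this end, let $g$ level off and then decrease to $0$ slowly enough for \eqref{eq:g} to hold.
\end{proof}

The second step splits a standard sphere off the overtwisted manifold. Obstructing fillings by cobordisms of this kind is a known strategy, see \cite{Ga,We,MNW,Zh}. We use the following theorem of Eliashberg and Murphy \cite[Theorem~1.1]{EM}: a connected almost symplectic cobordism between non-empty contact manifolds carries a Liouville structure inducing the given contact structures, provided that the concave boundary is overtwisted and, in dimension $4$, the convex boundary is too.

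\begin{lemma}\label{lem:Y}
Let $X$ be as in Proposition~\ref{prop:main}, and suppose that $[a]$, $[b_1]$, $[b_2]$ extend over $X$. Then there is a connected strong cobordism $(Y,\omega_Y)$ from $V_+$ to a non-empty contact manifold such that
\begin{itemize}
\item[(i)] $Y$ contains a neighborhood of a hyperplane $H\subset\CC P^{n+1}$, with a multiple of the Fubini--Study form;
\item[(ii)] $a,b_1,b_2$ extend to closed forms on $Y$ that vanish near $H$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X'$ be $[0,1]\times V'$ with an open interior ball removed. It deformation retracts to the union of $\{0\}\times V'$, the new boundary sphere, and an arc joining them. Hence it has an almost symplectic structure inducing the given contact structure on $\{0\}\times V'$ and the standard almost contact structure on the sphere, the latter being regarded as a convex boundary component. Realize the almost contact structures on the sphere and on $\{1\}\times V'$ by overtwisted contact structures \cite{BEM}. Then $X'$ becomes a Liouville cobordism by \cite{EM}.

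The overtwisted sphere has a Liouville cobordism to the standard sphere, by \cite{EM} if $n\ge2$ and by \cite{EH} if $n=1$. The standard sphere is capped by the complement of a ball in $\CC P^{n+1}$. Stack these pieces on top of $X$, rescaling and inserting parts of symplectizations as usual. The result $Y$ has convex boundary $\{1\}\times V'$.

The three classes extend over $[0,1]\times V'$ and are exact near the removed ball. We may thus choose representatives that vanish there, and extend them by zero.
\end{proof}

The last step is McDuff's argument \cite{Mc} that the standard sphere is not co-fillable, with an additional torus factor.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Suppose that the class extends. Then so do its K\"unneth components, and Lemma~\ref{lem:Y} applies. We may assume that $Y$ has a collar $[1,1+\epsilon)\times V$ on which $\omega_Y=d(t\alpha_V)$ and on which $a,b_j$ are pulled back from $V$. Formula \eqref{eq:Omega} defines $\Omega$ on $Y\times\TT^2$.

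Choose an $\omega_Y$-compatible $J_Y$ that is standard near $H$ and cylindrical on a collar of the convex boundary. Let $J=J_Y\oplus i$ on $Y\times\TT^2$. There is a constant $C$ such that, for $v\in TY$ and $w\in T\TT^2$,
\[
(N\omega_Y+\Omega)\bigl(v+w,J(v+w)\bigr)\ge(N-C)\,|v|^2-C\,|v|\,|w|+c\,|w|^2\;.
\]
As $c>0$, the closed form $N\omega_Y+\Omega$ tames $J$ for large $N$. Truncate the manifold from Lemma~\ref{lem:straighten} at $t=N$, glue it to $(Y\times\TT^2,N\omega_Y+\Omega)$, and let $Z$ be the interior of the result. Extend $J$ to a tame structure on $Z$.

On the product of the convex collar with $\TT^2$, the Liouville coordinate is subharmonic along holomorphic curves. A holomorphic sphere that meets this region is therefore contained in it. Its $Y$-component is constant by exactness, and its $\TT^2$-component is constant because $\pi_2(\TT^2)=0$. So all non-constant stable maps of genus $0$ avoid this region, and lie in a fixed compact subset of $Z$.

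Consider the class $\ell$ of a line in $H\times\{*\}$. It has $c_1(\ell)=n+2$ and intersection number $1$ with the complex hypersurface $D=H\times\TT^2$. Pick distinct points $x_0,x_1\in H$, and a path $\zeta_t$ in $Z$ from $(x_0,*)$ into the convex collar. We apply Theorem~\ref{thm:count} to $\ell$ with the constraints
\[
C_t=\{\zeta_t\}\;,\qquad C'=\{x_1\}\times\TT^2\;.
\]
Their codimensions add up to $4n+6$, as required. The moduli space is compact by Gromov's theorem, and $\cM_1$ is empty.

Let $u\in\cM_0$. A non-constant sphere in $D$ has intersection number with $D$ equal to its degree, which is positive. Any other sphere that meets $D$ also intersects it positively. Thus exactly one non-constant component of $u$ meets $D$, with intersection number $1$. It passes through two distinct points of $D$, so it lies in $D$, and it is the line through $x_0$ and $x_1$ in $H\times\{*\}$. Connectedness and stability exclude further components.

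The normal bundle of this line in $Z$ is $\mathcal O(1)^n\oplus\mathcal O$. Hence it is regular, and the evaluation map is transverse to $C_0\times C'$. So $\cM_0$ counts $\pm1$, contradicting Theorem~\ref{thm:count}.
\end{proof}

\begin{thmBa}
If $\BO(\Sigma,\phi)$ has a weak filling with $\pm c>0$, then $V_\pm$ is tight.
\end{thmBa}

\begin{proof}
If $c>0$ and $V_+$ were overtwisted, the trivial cobordism would violate Proposition~\ref{prop:main}. By Theorem~\ref{thm:LMN}, a filling with $c<0$ is a filling of $\BO(\Sigma,\phi^{-1})$ with $c>0$.
\end{proof}

\section{Obstructions to strong fillings}\label{sec:strong}

A strong filling has $c=0$, but it can be perturbed to both sides.

\begin{thmBb}
If $\BO(\Sigma,\phi)$ is strongly fillable, then $V_+$ and $V_-$ are tight.
\end{thmBb}

\begin{proof}
By Theorem~\ref{thm:BGM}, a strong filling $(W,\omega)$ carries closed $1$-forms $\eta_1,\eta_2$ whose restrictions to $\{*\}\times\TT^2$ are cohomologous to $dy_1,dy_2$. For small $\epsilon>0$ the forms
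\begin{equation}\label{eq:perturb}
\omega_\pm=\omega\pm\epsilon\,\eta_1\wedge\eta_2
\end{equation}
are symplectic and define weak fillings with $c=\pm\epsilon$. Apply Theorem~\ref{thm:weak}.(a) to both.
\end{proof}

The same argument works for every weak filling with $c=0$ in which $[\{*\}\times\TT^2]$ is non-zero in real homology.

\begin{thmA}
For a surface $\Sigma$, strong and Weinstein fillability of $\BO(\Sigma,\phi)$ are both equivalent to $\phi$ being isotopic to the identity relative to $\p\Sigma$.
\end{thmA}

\begin{proof}
If $\phi$ is isotopic to the identity, it is symplectically so by Moser's argument. Theorem~\ref{thm:LMN} then gives a Weinstein filling, which is also a strong filling.

Conversely, suppose that there is a strong filling, so that $V_+$ and $V_-$ are tight. By Honda, Kazez and Mati\'c \cite[Theorem~1.1]{HKM}, every open book of a tight contact $3$-manifold is right-veering. This means that the image of each properly embedded oriented arc $\Delta$ is either isotopic to $\Delta$ with fixed endpoints, or starts to the right of $\Delta$. We write $\phi(\Delta)\ge\Delta$ for this relation.

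We also have $\phi^{-1}(\Delta)\ge\Delta$, and applying $\phi$ gives $\Delta\ge\phi(\Delta)$. Hence $\phi$ preserves the isotopy class of every arc. Applying this to a system of arcs that cuts $\Sigma$ into a disk shows that $\phi$ is isotopic to the identity relative to $\p\Sigma$.
\end{proof}

In higher dimensions we make use of the cobordism in Proposition~\ref{prop:main}. The case $k=0$ of the next statement is \cite[Corollary~H]{BGM}.

\begin{proposition}\label{prop:positive}
Let $n\ge2$, let $(\Sigma,\psi)$ be a positive stabilization, and let $\phi=\tau_{L_1}\cdots\tau_{L_k}\psi$ for Lagrangian spheres $L_1,\dots,L_k\subset\Sigma$. Then $\BO(\Sigma,\phi)$ is not strongly fillable.
\end{proposition}

\begin{proof}
Composing a monodromy with a positive Dehn twist corresponds to attaching a Weinstein $(n+1)$-handle \cite{vK}. So $k$ such handles give a cobordism $X$ from $V_-$ to the overtwisted manifold $\OB(\Sigma,\psi^{-1})$. Since $n+1\ge3$, all classes of degree one extend from $V_-\times\TT^2$ to $X\times\TT^2$.

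For a strong filling, $[\omega|_{\p W}]=0$. The boundary class of the form $\omega_-$ in \eqref{eq:perturb} is then a product of classes of degree one, and so it extends. This contradicts Proposition~\ref{prop:main} for $\BO(\Sigma,\phi^{-1})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:braids}]
For $\gamma=1$, use Theorem~\ref{thm:LMN}. By Dehornoy \cite{De}, a braid $\gamma\ne1$ is represented by a word in which some standard generator $\sigma_i$ occurs, and occurs with one sign only. By Theorem~\ref{thm:LMN} we may assume that this sign is positive. Then $\gamma$ is conjugate to $\gamma'\gamma_0\sigma_i$, where $\gamma'$ is a product of conjugates of $\sigma_i$ and $\gamma_0$ does not involve $\sigma_i$.

A cotangent fiber of the $i$-th sphere, away from the plumbing regions, is the cocore of a handle. The $i$-th sphere crosses this handle once and the other spheres avoid it. Thus $\phi_{\gamma_0\sigma_i}$ is a positive stabilization, and Proposition~\ref{prop:positive} applies.
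\end{proof}

\section{Fillings in which the torus has zero area}\label{sec:zero}

We begin with a model for the outside of a filling. It is a version of the spinal open book on $\BO(\Sigma,\phi)$ observed by Lisi.

Let $\widehat\Sigma=\Sigma\cup([1,\infty)\times\p\Sigma)$ be the completion of $(\Sigma,\lambda)$, with $\lambda=r\,\lambda|_{\p\Sigma}$ on the end. Sets such as $\{r\le2\}$ are understood to contain $\Sigma$. The form $\phi^*\lambda-\lambda$ is closed and compactly supported in the interior of $\Sigma$. After composing $\phi$ with the flow of the vector field dual to $\lambda-\phi^*\lambda$, we may assume that $\phi^*\lambda=\lambda+dh$, with $h$ supported in the interior of $\Sigma$.

Let $p=(p_1,p_2)\in\RR^2$ have polar angle $\theta\in[0,2\pi]$. Remove $\Sigma\times\{0\}$ from $\widehat\Sigma\times\RR^2$, cut along the positive $p_1$-axis, and glue $x$ at $\theta=2\pi$ to $\phi(x)$ at $\theta=0$. Call the resulting manifold $E$. Near the cut, we use the $\widehat\Sigma$-coordinate continued from $\{p_2>0\}$. If $\chi(\theta)$ is $0$ near $0$ and $1$ near $2\pi$, then $\lambda_E=\lambda+d(\chi h)$ is well defined on $E$. On $E\times\TT^2$ put
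\[
\Lambda=\lambda_E+p_1\,dq_1+p_2\,dq_2\;,\qquad\omega_0=d\Lambda\;.
\]
Choose a smooth function $s$ on $\widehat\Sigma$ that vanishes on $\Sigma$ and depends only on $r$ elsewhere, with $s'>0$ for $r>1$ and $s=r-1$ for $r\ge2$. Then $E$ deformation retracts to
\[
V=\{s+|p|^2=1\}\;,\quad\text{which bounds}\quad E^+=\{s+|p|^2\ge1\}\;.
\]
The Liouville field of $\Lambda$ scales $p$, and it also scales $r$ where $r\ge1$. So it points transversely into $E^+\times\TT^2$.

\begin{lemma}\label{lem:model}
There is a contactomorphism $\BO(\Sigma,\phi)\cong(V\times\TT^2,\ker\Lambda)$ preserving the tori $\{*\}\times\TT^2$.
\end{lemma}

\begin{proof}
For large $C$, the form $\alpha_V=\lambda_E+C\,(p_1\,dp_2-p_2\,dp_1)$ on $V$ is the usual contact form of $\OB(\Sigma,\phi)$. Together with $f=p_1+ip_2$ it is a representation, because $\alpha_V/|f|$ restricts to $\lambda_E/\sqrt{1-s}$ on each page. The substitution $q_1=y_1+Cp_2$, $q_2=-y_2-Cp_1$, of the kind used in \cite[Sections~3 and~4]{LMN}, turns $\Lambda$ into $\alpha_V+\beta$.
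\end{proof}

The next proof counts spheres in a cap, as in \cite{MNW,BGM}. The new difficulty is that the symplectic form of a weak filling need not extend over the cap. We will show that the relevant spheres stay in a region over which it does.

\begin{thmBc}
If $\BO(\Sigma,\phi)$ has a weak filling $(W,\omega)$ with $c=0$, then $\phi(\Delta_-)\cdot\Delta_+=\Delta_-\cdot\Delta_+$ for all properly embedded oriented disks $\Delta_\pm\subset\Sigma$ with complementary dimensions and disjoint boundaries.
\end{thmBc}

\begin{proof}
Make $\Delta_+$ transverse to $\Delta_-$ and to $\phi(\Delta_-)$, and extend both disks cylindrically to $\widehat\Sigma$. Choose tubular neighborhoods $U'_\pm\subset U_\pm$ of $\Delta_\pm$ with $\overline{U'_\pm}\subset U_\pm$.

\emph{Step 1: the cap.} Represent $[\omega|_{\p W}]$ by
\[
\Omega=a+b_1\wedge dq_1+b_2\wedge dq_2\;,
\]
with closed forms $a,b_1,b_2$ on $E$. As $\Delta_\pm$ are contractible, we can arrange that $b_1$ vanishes on the two sets $U_\pm\times\{\pm p_1>2\}$.

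For every small $\delta>0$, the manifold $W$ has a symplectic form that equals $\omega_\delta=\omega_0+\delta\Omega$ near $\p W=V\times\TT^2$. To see this, apply Lemma~\ref{lem:collar}, truncate at $t=1/\delta$ and multiply by $\delta$. On a fixed collar, the result differs from $\omega_\delta$ by $\delta$ times a fixed exact form, whose primitive we cut off.

Attach to $W$ the part of $E^+\times\TT^2$ where $r<3$, $|p_1|\le3$ and $|p_2|<3$, and collapse the $q_1$-circles along $p_1=\pm3$. Call the result $Z$. The $(p_1,q_1)$-cylinder becomes a sphere $S$ of area $12\pi$. We denote the $(p_2,q_2)$-annulus by $A$. The poles of $S$ give hypersurfaces $D_\pm\cong\{r<3\}\times A$. The forms $\omega_0$, $a$ and $b_2\wedge dq_2$ are smooth across $D_\pm$, whereas $b_1\wedge dq_1$ need not be.

Choose a compatible complex structure on $S$, and the one on $A$ for which $p_2+iq_2$ is holomorphic. Choose a compatible $J_\Sigma$ on $\widehat\Sigma$ that is cylindrical for $r\ge1$. Outside $W$, let $J$ be the product of these three, with one modification. Over the strip $\{p_1>0,\ |p_2|\le1/2\}$, replace $J_\Sigma$ by a path from $\phi_*J_\Sigma$ to $J_\Sigma$ that is parametrized by $p_2$ and is constant outside $\Sigma$.

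Then $J$ is $\omega_0$-compatible. The neighborhoods $N_\pm=\{\pm p_1>2\}$ are almost complex products $D_\pm\times\DD$. We write $(x,z,w)$ for their points, with $x\in\widehat\Sigma$, $z\in A$, and $w$ in the open unit disk.

\emph{Step 2: the symplectic region.} The manifolds $(D_\pm,\omega_0)$ are exact, so they contain no non-constant holomorphic spheres. Consider holomorphic maps $v\colon\DD\to D_\pm$ of $\omega_0$-area at most $26\pi$ with image in the compact set $\{r\le2,\ |p_2|\le2\}$. Since no bubbling can occur, their derivatives are uniformly bounded on $\{|w|\le1/2\}$. Hence there is a $\rho\in(0,1/2)$, independent of $\delta$, such that
\begin{equation}\label{eq:rho}
v(0)\in\Delta_\pm\times A\quad\Longrightarrow\quad v(w)\in U'_\pm\times A\ \text{ for }|w|\le\rho\;.
\end{equation}
Let $Z^\circ$ be the complement in $Z$ of the two closed sets
\[
\bigl\{(x,z,w)\in N_\pm\bigm| x\notin U_\pm,\ |w|\le\rho/2\bigr\}\;.
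\]
On $Z^\circ\setminus W$ the form $\Omega$ is smooth and bounded. Now fix $\delta$ so small that $\omega_\delta$ lies between $\frac12\omega_0$ and $\frac{13}{12}\omega_0$ on all complex lines there. Then $(Z^\circ,\omega_\delta)$ is symplectic, and we extend $J$ over $W$ as a tame structure.

Let $\cA\subset H_2(Z^\circ)$ consist of the classes with area at most $13\pi$, with $c_1=2$, and with intersection number $1$ with each of $D_\pm\cap Z^\circ$. For $t\in[0,1]$ let $z_t=(2-4t,0)\in A$, and put
\[
C_t=\Delta_-\times\{z_t\}\subset D_-\;,\qquad C'=\Delta_+\times A\subset D_+\;.
\]
Their codimensions in $Z^\circ$ add up to $2n+6$, as Theorem~\ref{thm:count} requires. Let $\cM_t$ be the corresponding moduli spaces.

\emph{Step 3: compactness.} The regions $\{p_2>1\}$, $\{p_2<-1\}$ and $\{r>2\}$ are almost complex products. Along holomorphic curves in them, $p_2$ is harmonic and $r$ is subharmonic. If $u\in\cM_t$ meets one of these regions, it lies entirely in that region by the maximum principle. Its components in $\widehat\Sigma$ and $A$ are then constant by exactness. So $u$ is a sphere $\{x\}\times S\times\{z_t\}$, marked at the poles. Here $r(x)>2$ is impossible, since $\Delta_-$ and $\Delta_+$ are disjoint outside $\Sigma$. Thus every $u\in\cM_t$ lies in the compact subset $W\cup\{r\le2,\ |p_2|\le2\}$ of $Z$.

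No non-constant component of $u$ lies in a slice $D_\pm\times\{w\}$. On the part of the non-constant components mapped to $N_\pm$, the function $w\circ u$ is therefore a branched covering of $\DD$, of degree $u\cdot D_\pm=1$. So the image of $u$ in $N_\pm$ is the graph of a holomorphic map $v\colon\DD\to D_\pm$. This map has $\omega_0$-area at most $26\pi$, and $v(0)\in\Delta_\pm\times A$ because of the constraints.

By \eqref{eq:rho}, the curve $u$ avoids the open sets $\{x\notin\overline{U'_\pm},\ |w|<\rho\}$, whose union contains $Z\setminus Z^\circ$. All our curves thus lie in a compact subset of $Z^\circ$, and Gromov compactness applies.

\emph{Step 4: the two counts.} By Step 3, $\cM_0$ consists of the spheres $\{x\}\times S\times\{z_0\}$ with $x\in\Delta_-\cap\Delta_+$. A sphere $\{x\}\times S\times\{z_1\}$ passes on the other side of $W$, and it meets $D_+$ at $(\phi(x),z_1)$. So $\cM_1$ corresponds to $\phi(\Delta_-)\cap\Delta_+$. All these spheres do lie in $Z^\circ$ and represent classes in $\cA$.

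Their normal bundles are holomorphically trivial. They are therefore regular, and the nearby spheres are parametrized by $(x,z)\in\widehat\Sigma\times A$ with its complex orientation. The evaluation map is transverse to the constraints, and the signs are the intersection signs in $\Sigma$, up to one overall sign. Theorem~\ref{thm:count} gives the claimed equality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonfillable}]
Write $\phi=\phi_0\tau_L$. Both $V_+$ and $V_-$ are overtwisted, so a weak filling would have $c=0$ by Theorem~\ref{thm:weak}.(a). Let $\Delta_\pm$ be disjoint parallel copies of the cocore of the stabilizing handle. They are fixed by $\phi_0$, and each meets $L$ once. By the Picard--Lefschetz formula,
\[
\phi(\Delta_-)\cdot\Delta_+=\tau_L(\Delta_-)\cdot\Delta_+=\pm1\;.
\]
Since $\Delta_-\cdot\Delta_+=0$, this contradicts Theorem~\ref{thm:weak}.(c).
\end{proof}

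\begin{proof}[Proof of Corollary~\ref{cor:pants}]
If all $k_j\ge0$ or all $k_j\le0$, then one of $V_\pm$ is Weinstein fillable, and Theorem~\ref{thm:LMN} applies. Otherwise neither $\phi$ nor $\phi^{-1}$ is right-veering. Then both $V_\pm$ are overtwisted, and a weak filling would have $c=0$. Let $\Delta_-$ and $\Delta_+$ be arcs joining the $j$-th boundary component to the two other ones. Then $\phi(\Delta_-)\cdot\Delta_+-\Delta_-\cdot\Delta_+=\pm k_j$. So Theorem~\ref{thm:weak}.(c) forces every $k_j$ to vanish, a contradiction.
\end{proof}

\section{Exact fillings}\label{sec:exact}

The $s$-cobordism theorem was used in \cite{BGZ,BGM} to identify fillings. Here we use it to identify the monodromy. Recall that free abelian groups have trivial Whitehead group \cite{BHS}. The following unwrapping argument is classical.

\begin{lemma}\label{lem:unwrap}
Let $Q$ be a compact manifold of dimension at least $5$ with connected boundary, such that $\pi_1(Q)$ is free abelian and $\pi_1(\p Q)\to\pi_1(Q)$ is onto. Let $\psi$ be a diffeomorphism of $\p Q$. If $\psi\times\id$ extends to a diffeomorphism of $Q\times\SS^1$, then $\psi$ extends to a diffeomorphism of $Q$.
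\end{lemma}

\begin{proof}
The extension preserves the homomorphism $\pi_1(Q\times\SS^1)\to\pi_1(\SS^1)$, since it does so on the boundary. It therefore lifts to a diffeomorphism $F$ of $Q\times\RR$ that equals $\psi\times\id$ on the boundary.

For large $N$, let $Y$ be the region between $Q\times\{0\}$ and $F(Q\times\{N\})$. Both $Q\times[0,\infty)$ and $F(Q\times(-\infty,N])$ deformation retract to $Y$, so $Y$ is an $h$-cobordism. By the $s$-cobordism theorem there is a diffeomorphism $G\colon Q\times[0,N]\to Y$ that is the identity on $Q\times\{0\}$ and on $\p Q\times[0,N]$. The restriction of $G^{-1}\circ F$ to $Q\times\{N\}$ extends $\psi$.
\end{proof}

\begin{thmCa}
Let $\Sigma$ be simply connected of dimension at least $6$. If $\BO(\Sigma,\phi)$ has an exact filling $W$, then $\phi$ is smoothly isotopic to the identity relative to $\p\Sigma$.
\end{thmCa}

\begin{proof}
We first show that $\Sigma\times\TT^2\to W$ is a homotopy equivalence. By Theorem~\ref{thm:BGM} it induces an isomorphism $\ZZ^2\to\pi_1(W)$. The covering $W_k$ belonging to $k\ZZ^2$ is an exact filling of $\ker(\alpha_V+k\beta)$, which is again the Bourgeois structure. So Theorem~\ref{thm:BGM} also gives $H_*(W_k,\Sigma\times\TT^2)=0$ for all $k\ge1$.

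Let $R=\ZZ[t_1^{\pm1},t_2^{\pm1}]$ and $I_k=(t_1^k-1,t_2^k-1)$. The relative chain complex of the universal coverings is a finite free $R$-complex, and it becomes acyclic after tensoring with any $R/I_k$. Suppose that it is not acyclic. Its lowest non-zero homology module $M$ then satisfies $M/I_kM=0$ for all $k$. But $M$ is finitely generated, so it surjects onto $R/\mathfrak m$ for a maximal ideal $\mathfrak m$. This field is finite, so $\mathfrak m$ contains some $I_k$, a contradiction. Whitehead's theorem now gives the homotopy equivalence.

Let $Q$ be $\Sigma\times[0,1]$ with its corners rounded. Cutting along two opposite pages presents $V$ as $Q\cup_\psi Q$, where $\psi$ is $\phi$ on $\Sigma\times\{1\}$ and the identity on the rest of $\p Q$. By the above, $W$ is an $h$-cobordism, relative to the boundary, between the two copies of $Q\times\TT^2$. It is a product by the $s$-cobordism theorem, so $\psi\times\id$ extends to a diffeomorphism of $Q\times\TT^2$.

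Two applications of Lemma~\ref{lem:unwrap} show that $\psi$ extends over $Q$. In other words, $\phi$ is pseudo-isotopic to the identity relative to $\p\Sigma$. For compact simply connected manifolds of dimension at least $6$, pseudo-isotopy implies isotopy \cite{Ce,HW}.
\end{proof}

For part~(b) we move the Lagrangians $L\times\TT^2$, which appear as pre-Lagrangians in \cite[Section~5]{LMN}, once around the open book.

\begin{thmCb}
If $\BO(\Sigma,\phi)$ has an exact filling $W$, then every closed exact Lagrangian $L\subset\Sigma$ is isomorphic to $\phi(L)$ in the ungraded cohomological Fukaya category over $\ZZ_2$.
\end{thmCb}

\begin{proof}
By Lemma~\ref{lem:model}, we can write the completion of $W$ as $\widehat W=W\cup(E^+\times\TT^2)$, with a Liouville form $\Lambda$ that extends the one above. By Theorem~\ref{thm:BGM}, the composition
\[
H^1(W)\to H^1(V\times\TT^2)\to H^1(\Sigma\times\TT^2)
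\]
is an isomorphism. The second map is injective, because $\pi_1(\Sigma)\to\pi_1(V)$ is onto. So $dq_1,dq_2$ extend to closed $1$-forms $\eta=(\eta_1,\eta_2)$ on $\widehat W$.

For $v\in\RR^2$, the symplectic vector field dual to $v\cdot\eta$ is the translation of $p$ by $v$ outside $W$. It is therefore complete. Its time-one map $\Psi_v$ satisfies $\Psi_v^*\Lambda=\Lambda+v\cdot\eta$ and $\Psi_v^*\eta=\eta$, up to exact forms.

Let $p(\theta)=2(\cos\theta,\sin\theta)$ for $\theta\in[0,2\pi]$. The Lagrangian $L_\theta=L\times\{p(\theta)\}\times\TT^2$ is exact for $\Lambda_\theta=\Lambda-p(\theta)\cdot\eta$. Consequently $\Psi_{p(0)-p(\theta)}(L_\theta)$ is a path of Lagrangians that are exact for $\Lambda_0$. It joins $L\times\{p(0)\}\times\TT^2$ to $\phi(L)\times\{p(0)\}\times\TT^2$. These two are thus Hamiltonian isotopic, and isomorphic in the Fukaya category of the Liouville manifold $(\widehat W,\Lambda_0)$.

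Both lie in a Liouville subdomain $\Sigma\times\{|p-p(0)|\le\epsilon\}\times\TT^2$, with rounded corners, whose completion is $\widehat\Sigma\times T^*\TT^2$. By the maximum principle of \cite[Lemma~7.2]{AS}, their Floer groups and products can be computed in this subdomain. There the K\"unneth isomorphisms
\[
HF(L'\times\TT^2,L''\times\TT^2)\cong HF(L',L'')\otimes H^*(\TT^2;\ZZ_2)
\]
respect products. Applying the ring homomorphism $H^*(\TT^2;\ZZ_2)\to\ZZ_2$ to a pair of mutually inverse isomorphisms gives mutually inverse isomorphisms between $L$ and $\phi(L)$.
\end{proof}

\appendix

\section{Counting holomorphic spheres}

Let $(Z,\omega)$ be a symplectic manifold of dimension $2m$ without boundary, and let $J$ be a tame almost complex structure. Let $\cA\subset H_2(Z)$ be a set of classes with the same Chern number $d$. Let $C'$ and $C_t$, $t\in[0,1]$, be properly embedded cooriented submanifolds, where $C_t$ is a smooth isotopy and
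\[
\operatorname{codim}C_t+\operatorname{codim}C'=2(m+d-1)\;.
\]
Denote by $\cM_t$ the space of stable $J$-holomorphic maps of genus $0$ with class in $\cA$ and with two marked points, the first mapped to $C_t$ and the second to $C'$.

\begin{theorem}\label{thm:count}
Suppose that $\bigcup_t\{t\}\times\cM_t$ is compact, and that $\cM_0$ and $\cM_1$ consist of embedded Fredholm regular spheres at which the evaluation map is transverse to the constraints. Then the signed counts of $\cM_0$ and $\cM_1$ agree.
\end{theorem}

This is the cobordism invariance of the virtual count of stable maps, together with the fact that the virtual count is the actual one in the transverse case \cite{FO,HWZ,Pa}. These references take $Z$ to be closed. The construction takes place near the moduli space, however, and closedness only serves to make that space compact. It is applied to manifolds with boundary in the same way in \cite{MNW,BGM}. For Theorem~\ref{thm:five} and Corollary~\ref{cor:pants} we only need $m=3$. Then $Z$ is semipositive, and the methods of \cite{MS} suffice.

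\begin{thebibliography}{BGMZ}

\bibitem[AS]{AS} M.~Abouzaid and P.~Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. \textbf{14} (2010).

\bibitem[AZ]{AZ} R.~Avdek and Z.~Zhou, \emph{Bourgeois' contact manifolds are tight}, arXiv:2404.16311.

\bibitem[BGZ]{BGZ} K.~Barth, H.~Geiges and K.~Zehmisch, \emph{The diffeomorphism type of symplectic fillings}, J. Symplectic Geom. \textbf{17} (2019).

\bibitem[BHS]{BHS} H.~Bass, A.~Heller and R.~Swan, \emph{The Whitehead group of a polynomial extension}, Publ. Math. IH\'ES \textbf{22} (1964).

\bibitem[BEM]{BEM} M.~S. Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. \textbf{215} (2015).

\bibitem[Bo]{Bo} F.~Bourgeois, \emph{Odd dimensional tori are contact manifolds}, Int. Math. Res. Not. (2002).

\bibitem[BGM]{BGM} J.~Bowden, F.~Gironella and A.~Moreno, \emph{Bourgeois contact structures: tightness, fillability and applications}, Invent. Math. \textbf{230} (2022); arXiv:1908.05749.

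\bibitem[BGMZ]{BGMZ} J.~Bowden, F.~Gironella, A.~Moreno and Z.~Zhou, \emph{Tight contact structures without symplectic fillings are everywhere}, arXiv:2211.03680.

\bibitem[CG]{CG} R.~Cardona and F.~Gironella, \emph{Fillability obstructions for high-dimensional confoliations}, arXiv:2410.06918.

\bibitem[CMP]{CMP} R.~Casals, E.~Murphy and F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[Ce]{Ce} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970).

\bibitem[De]{De} P.~Dehornoy, \emph{Braid groups and left distributive operations}, Trans. Amer. Math. Soc. \textbf{345} (1994).

\bibitem[EM]{EM} Y.~Eliashberg and E.~Murphy, \emph{Making cobordisms symplectic}, J. Amer. Math. Soc. \textbf{36} (2023); arXiv:1504.06312.

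\bibitem[EH]{EH} J.~Etnyre and K.~Honda, \emph{On symplectic cobordisms}, Math. Ann. \textbf{323} (2002).

\bibitem[FO]{FO} K.~Fukaya and K.~Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology \textbf{38} (1999).

\bibitem[Ga]{Ga} D.~Gay, \emph{Four-dimensional symplectic cobordisms containing three-handles}, Geom. Topol. \textbf{10} (2006).

\bibitem[Gi]{Gi} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM, Beijing 2002, Vol.~II.

\bibitem[HW]{HW} A.~Hatcher and J.~Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque \textbf{6} (1973).

\bibitem[HWZ]{HWZ} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{Applications of polyfold theory I: the polyfolds of Gromov--Witten theory}, Mem. Amer. Math. Soc. \textbf{248} (2017).

\bibitem[HKM]{HKM} K.~Honda, W.~Kazez and G.~Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. \textbf{169} (2007).

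\bibitem[vK]{vK} O.~van Koert, \emph{Lecture notes on stabilization of contact open books}, M\"unster J. Math. \textbf{10} (2017).

\bibitem[LMN]{LMN} S.~Lisi, A.~Marinkovi\'c and K.~Niederkr\"uger, \emph{On properties of Bourgeois contact structures}, Algebr. Geom. Topol. \textbf{19} (2019); arXiv:1801.00869.

\bibitem[MNW]{MNW} P.~Massot, K.~Niederkr\"uger and C.~Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. \textbf{192} (2013).

\bibitem[Mc]{Mc} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. \textbf{103} (1991).

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[Pa]{Pa} J.~Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. \textbf{20} (2016).

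\bibitem[We]{We} C.~Wendl, \emph{Non-exact symplectic cobordisms between contact $3$-manifolds}, J. Differential Geom. \textbf{95} (2013).

\bibitem[Wu]{Wu} W.~Wu, \emph{Exact Lagrangians in $A_n$-surface singularities}, Math. Ann. \textbf{359} (2014).

\bibitem[Zh]{Zh} Z.~Zhou, \emph{Algebraic planar torsion in contact manifolds}, arXiv:2603.06031.

\end{thebibliography}

\end{document}
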